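# Existence of McDuff superrigid groups, and the groups W\*-equivalent to an infinite direct sum

Claude

*Autonomous unpublished manuscript*

**Abstract.** A group $G$ with McDuff factor $L(G)$ is *McDuff superrigid* if $L(H)\cong L(G)$ forces $H\cong G\times A$ with $A$ amenable and ICC. The examples proposed so far are infinite direct sums of W\*-superrigid property (T) groups. We show that these groups are not McDuff superrigid, and we determine all groups that have the same factor. We then give a different construction of continuum many McDuff superrigid groups.

## 1. Introduction

Discrete groups are countable, and the trivial group counts as ICC. We write $R$ for the hyperfinite II₁ factor. If $L(G)\cong L(G)\bar\otimes R$, then $L(G)\cong L(G\times A)$ for every amenable ICC group $A$. Ariza Mejía, Chifan, Osin and Sun [AMCOS] asked whether this can be the only failure of W\*-superrigidity, and introduced the definition above.

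**Previous work.** The first W\*-superrigid groups are due to Ioana, Popa and Vaes [IPV]. The first with property (T) are the wreath-like products of Chifan, Ioana, Osin and Sun [CIOS]. Recall that $\mathcal{WR}(A,B\curvearrowright I)$ consists of the extensions $1\to\bigoplus_IA\to K\to B\to1$ in which conjugation permutes the summands according to $B\curvearrowright I$. Let $\mathcal W$ be the class of such groups $K$ that have property (T), with $A$ nontrivial abelian, $B$ a nontrivial ICC subgroup of a hyperbolic group, and amenable stabilizers.

Following Chifan and Udrea [CU], it is asserted in [AMCOS, Corollary 2.6] that $\bigoplus_nK_n$ is McDuff superrigid when the $K_n\in\mathcal W$ have bounded cocycles. Chifan and Yang [CY] proved that groups in $\mathcal W$ are biexact. Using Ding and Drimbe [DD], they deduced the same assertion for all $K_n\in\mathcal W$.

These assertions are false, as Section 2 shows by a short argument. The existence problem is therefore left unresolved by those papers. Our main theorem solves it.

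**Theorem A.** *There are $2^{\aleph_0}$ pairwise non-isomorphic ICC groups $G$ such that $L(G)$ is McDuff and, for every group $H$,*
$$L(H)\cong L(G)\iff H\cong G\times A\ \text{ for some amenable ICC group }A.$$

We also obtain the correct classification for direct sums.

**Theorem B.** *Let $K_n\in\mathcal W$ for $n\geq1$, and let $N=\bigoplus_nK_n$. Then $L(H)\cong L(N)$ if and only if $H$ is ICC and contains a copy of $N$ such that each $K_n$ is a direct factor of $H$ and $H/N$ is amenable. The group $N$ is never McDuff superrigid.*

For example, $N$ has the same factor as every group $H$ with $N\le H\le\prod_nK_n$ and $H/N$ amenable.

**The construction.** The groups in Theorem A have the form $(\bigoplus_nK_n)\rtimes\Lambda$, where $\Lambda$ is generated by three property (T) groups $\Gamma_0,\Gamma_1,\Gamma_2$. Each $\Gamma_j$ normalizes a finite subgroup of $K_n$. These three finite subgroups are close enough to produce noncommuting central sequences. However, the corresponding finite quotients of the $\Gamma_j$ are arithmetically incompatible. This prevents $L(G)$ from absorbing any nontrivial outer action of $\Lambda$ on an amenable group. The examples are not finitely generated.

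## 2. The counterexample

**Proposition 1.** *Let $K_n$ be ICC groups with property (T), and let $k_n\in K_n$ have infinite order. Put $N=\bigoplus K_n$, $k=(k_n)$ and $H=\langle N,k\rangle\le\prod K_n$. Then $L(H)\cong L(N)$. But $H$ is not the product of an amenable group and a direct sum of property (T) groups.*

*Proof.* The group $H=N\rtimes\mathbb Z$ is ICC. By the spectral theorem, there are a unital matrix subalgebra $\mathbb C\neq D_n\subset L(K_n)$ and a unitary $y_n\in D_n$ with $\|y_n-u_{k_n}\|_2\le2^{-n}$. The product $z=\prod_ny_nu_{k_n}^*$ converges to a unitary in $L(N)$, and $zu_k$ acts on $L(K_n)$ as $\operatorname{Ad}y_n$. Hence
$$L(H)\cong\Big(\overline{\bigotimes}_n\big(D_n'\cap L(K_n)\big)\Big)\bar\otimes\Big(\big(\overline{\bigotimes}_nD_n\big)\rtimes\mathbb Z\Big).$$
The last tensor factor is an amenable II₁ factor. By [Co76] it is isomorphic to $R\cong\overline\bigotimes_nD_n$. Thus $L(H)\cong L(N)$.

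Suppose $H=N'\times A$, with $A$ amenable and $N'$ generated by property (T) groups. Since $H/N\cong\mathbb Z$, we have $N'\subset N$. The image of $K_n$ in $A$ is a finite normal subgroup of $H$, hence trivial. So $N'=N$, and $A\cong\mathbb Z$ centralizes $N$. This is impossible in $\prod K_n$. ∎

This contradicts [AMCOS, Theorem 2.5 and Corollary 2.6] and [CY, Corollary C]. It also contradicts [CU, Theorem A] and [DD, Theorem 6.2], as they are quoted in [AMCOS, §2.2].

The faulty step in [AMCOS] is in the proof of Theorem 8.5. Splittings $H=H_1\times\dots\times H_m\times\Theta_m$ for all $m$ do not imply $H=(\bigoplus H_n)\times\bigcap\Theta_m$. The counterexample does not affect these finite splittings, or the biexactness theorem of [CY].

## 3. Tools

We use Popa's intertwining relation $\prec$ and its strong form $\prec^s$ [Po]. We write $\mathrm{vC}_G(\Sigma)$ for the group of elements of $G$ with finite $\Sigma$-conjugacy class.

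Let $\Sigma\le\Gamma$, and let $\mathcal X\subset L(\Gamma)$ be norm bounded. Write $\mathcal X\Subset\Sigma$ if for every $\varepsilon>0$ there is a finite $F\subset\Gamma$ such that every $x\in\mathcal X$ is within $\varepsilon$ of $\ell^2(F\Sigma)$. For an algebra, this notation refers to its unit ball.

The relation $\Subset$ is preserved by finite intersections of subgroups, and by left multiplication by a fixed operator. If $\Sigma$ is normal, it is also preserved by right multiplication and by products of sets. If a group of unitaries $\mathcal U$ satisfies $\mathcal U\Subset\Sigma$, then $\mathcal U''\prec L(\Sigma)$.

When $M=L(H)$ has canonical unitaries $v_h$, we put $\Delta(v_h)=v_h\otimes v_h$, as in [IPV]. If $H$ is ICC, then $\Delta(M)'\cap M\bar\otimes M=\mathbb C$.

We use the following results.

**(F1)** [CIOS, Theorem 1.3]. Every $K\in\mathcal W$ is ICC. If $L(K)^s\cong L(H)$, then $s=1$, and the isomorphism comes from a group isomorphism, up to a character and an inner automorphism.

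**(F2)** [CY, Theorem A]. A wreath-like product with amenable base, biexact quotient and amenable stabilizers is biexact.

**(F3)** [Va08, Lemmas 3.5 and 3.7; Va13, §2; DHI, Lemma 2.4].
- If $X_1\prec X_2$, then $X_2'\cap M\prec X_1'\cap M$.
- If $X_1\prec X_2\prec^sX_3$, then $X_1\prec X_3$.
- If $X_1\prec X_2$ and the normalizer of $X_1$ has trivial relative commutant, then $X_1\prec^sX_2$.
- $X\Subset\Sigma$ implies $X\prec^sL(\Sigma)$.
- If $\Sigma$ is normal, the converse holds. In that case there is also a projection $z\in X'\cap M$ with $Xz\Subset\Sigma$ and $X(1-z)\not\prec L(\Sigma)$.

**(F4)** [BO, Theorem 15.1.5 and Proposition 15.2.3]. A group $\Gamma$ is biexact relative to a countable family $\mathcal G$ of subgroups exactly when $\Gamma\times\Gamma$ acts amenably on the spectrum of $\ell^\infty(\Gamma)/c_0(\Gamma;\mathcal G)$. In that case, every $X\subset L(\Gamma)$ with nonamenable relative commutant satisfies $X\prec L(\Sigma)$ for some $\Sigma\in\mathcal G$.

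**(F5)** [DHI, Theorem 4.1]. Let $M=L(H)$ be a II₁ factor and let $\Delta(X_1)\prec M\bar\otimes X_2$. Then there are decreasing subgroups $\Sigma_i\le H$ with $X_1\prec L(\Sigma_i)$ for all $i$ and $X_2'\cap M\prec L(\bigcup_iC_H(\Sigma_i))$. Consequently, if $X_2'\cap M$ is a property (T) factor, there are commuting subgroups $\Sigma,\Omega$ with $X_1\prec L(\Sigma)$ and $X_2'\cap M\prec L(\Omega)$.

**(F6)** [DHI, Theorem 6.1]. Suppose $L(H)=X_1\bar\otimes X_2$ with II₁ factors $X_i$, and $L(\Sigma_i)\prec^sX_i\prec^sL(\Sigma_i)$ for subgroups $\Sigma_i$. Then $H=H_1\times H_2$ and, after a unitary conjugacy, $L(H_1)=X_1^s$ and $L(H_2)=X_2^{1/s}$ for some $s>0$.

**(F7)** [PV, Theorem 1.4; DHI, Lemmas 2.6 and 2.7]. Let $M=B\rtimes\Lambda$ be a II₁ factor, with $\Lambda$ non-elementary hyperbolic. If a regular subalgebra $X$ is amenable relative to $B$, then $X\prec B$. Relative amenability holds when $X$ is generated by an increasing sequence of algebras $X_i\prec^sB$.

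## 4. Recovering the summands

In this section $\Lambda$ is either trivial or torsion-free non-elementary hyperbolic. It acts on groups $K_n\in\mathcal W$, $n\ge 1$, and we assume that
$$Y_n:=K_n\rtimes\Lambda\ \text{ is biexact},\qquad \mathrm{vC}_{Y_n}(K_n)=1.\tag{1}$$
Put
$$N=\bigoplus_n K_n,\qquad N_n=\bigoplus_{j\ne n}K_j,\qquad G=N\rtimes\Lambda,\qquad G_m=K_{\le m}\rtimes\Lambda,$$
$$M=L(G),\qquad B=L(N),\qquad P_n=L(K_n),\qquad P_n^c=L(N_n).$$
Define $P_{\le m}$ and $P_{>m}$ similarly. By (1), $P_n$ and $P_n^c$ are each other's relative commutants in $M$, and $B'\cap M=\mathbb C$. In particular, $G$ is ICC.

**Proposition 2.** *If $L(H)\cong M$, we can identify $L(H)=M$ so that the following hold.*

1. *There is a surjection $\pi:H\to\Lambda$ with $v_h\in Bu_{\pi(h)}$. Thus $B=L(H_0)$, where $H_0=\ker\pi$.*
2. *There are homomorphisms $H\to Y_n$, $h\mapsto h_n$, that lift $\pi$, and normal subgroups $K_n'\lhd H$. The $n$-th homomorphism maps $K_n'$ isomorphically onto $K_n$ and kills $K_j'$ for $j\neq n$.*
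3. *Let $\varphi_m(h)\in G_m$ be the element with images $h_1,\dots,h_m$. There are unitaries $w_m\in B$ with $w_m^*v_hw_m\in P_{>m}u_{\varphi_m(h)}$ for all $h\in H$, and $w_m^*v_hw_m\in\mathbb Tu_{\varphi_m(h)}$ for $h\in K'_{\le m}$.*
4. *With $N'=\bigoplus K_n'$, the group $H_0/N'$ is amenable.*

*Proof.* **Step 1: two zero–one laws.** Let $J\lhd G$ and $P=L(J)$, and assume $\Delta(P)\Subset G\times J$. We claim that, for every $\Omega\le H$,
$$L(\Omega)\prec P\ \Rightarrow\ L(\Omega)\Subset J,\qquad\qquad P\prec L(\Omega)\ \Rightarrow\ P\Subset\Omega.\tag{2}$$

For the first implication, let $z\ne0$ be the projection given by (F3), and suppose $z\neq1$. There are $h_i\in\Omega$ with $\|E_P(xv_{h_i}(1-z)y)\|_2\to0$ for all $x,y\in M$. Consider
$$(1\otimes(1-z))\,\Delta(v_{h_i}z)=(v_{h_i}\otimes v_{h_i}(1-z))\,\Delta(z).$$
The left side shows that this sequence is $\Subset G\times J$. The right side shows that its projection to $\ell^2(G\times FJ)$ tends to zero for every finite $F$. Its 2-norm is constant, so it vanishes. Thus $\Delta(z)\le1\otimes z$, and equality holds by comparing traces. This forces $z$ to be scalar, a contradiction.

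For the second implication, take a nonzero row $v$ over $M$ and a homomorphism $\theta:P\to M_d(L(\Omega))$ with $xv=v\theta(x)$. A nonzero entry $y$ of $v$ satisfies $(M\bar\otimes P)_1(1\otimes y)\Subset H\times\Omega$.

Since $\Delta((P)_1)(1\otimes y^*)\Subset G\times J$, this set is uniformly approximated by sums $\sum_{f\in F}(1\otimes u_f)x_f$, with $F$ finite and the $x_f\in M\bar\otimes P$ bounded. Hence
$$\Delta((P)_1)(1\otimes y^*y)\Subset H\times\Omega.$$
If $x=\sum x(h)v_h$, the coefficient of $\Delta(x)(1\otimes y^*y)$ at $(h,h)$ is $x(h)\tau(y^*y)$. Therefore $P\Subset\Omega$.

**Step 2: locating the comultiplication.** We prove that
$$\Delta(P_n^c)\Subset G\times N_n,\qquad\Delta(P_n)\Subset G\times K_n.\tag{3}$$

First, $G\times G$ is biexact relative to $\{G\times N_j,\ N_j\times G\}_{j\ge1}$. Indeed, each of its quotient maps onto $Y_j$ induces an equivariant map from the spectrum in (F4) to $\beta Y_j\setminus Y_j$. Since $G_m$ embeds in $Y_1\times\dots\times Y_m$, the group $(G_m\times G_m)^2$ acts amenably on that spectrum. Amenability of an action passes to increasing unions of subgroups.

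Write $n\to j$ if $\Delta(P_n^c)\Subset G\times N_j$. The algebra $\Delta(P_n^c)$ commutes with $\Delta(P_n)$, is flip invariant, and is normalized by every $\Delta(u_g)$. By (F4) and (F3), every $n$ has a successor.

Suppose $n\to j\to k$. By (F3), $M\bar\otimes\Delta(P_j^c)\Subset G\times G\times N_k$. Hence $(\mathrm{id}\otimes\Delta)\Delta(P_n^c)\Subset G\times G\times N_k$, and coassociativity gives $n\to k$.

If $n\ne j$, then $P_n\subset P_j^c$. So both $\Delta(P_n)$ and $\Delta(P_n^c)$ are $\Subset G\times N_k$, and hence so is $\Delta(B)$. In particular, (2) applies to $P_k^c$. By (F5) there are commuting $\Sigma,\Omega$ with $B\prec L(\Sigma)$ and $P_k\prec L(\Omega)$. Taking commutants and using (2) gives $L(\Sigma)\prec^sP_k^c$. Then $B\prec P_k^c$, which is false. So $n=j$, proving the first half of (3).

It follows that $\Delta(P_n)\Subset G\times N_j$ for all $j\ne n$. By property (T), for every $\varepsilon>0$ the unit ball of $\Delta(P_n)$ lies within $\varepsilon$ of $M\bar\otimes L(G_m)$ for some $m\ge n$. Since $G_m\cap\bigcap_{j\le m+1,\,j\ne n}N_j=K_n$, the second half follows.

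Now (F5), (F3) and (2) give, for each $n$, commuting subgroups $\Sigma,\Omega\le H$ with
$$P_n^c\Subset\Sigma,\qquad L(\Sigma)\Subset N_n,\qquad P_n\Subset\Omega,\qquad L(\Omega)\Subset K_n.\tag{4}$$

**Step 3: proof of assertion 1.** We may assume $\Lambda\ne1$. Fix $n$, and let $\hat\Sigma,\hat\Omega$ be the normal closures of $\Sigma,\Omega$.

A group $\Sigma'$ generated by finitely many conjugates of $\Sigma$ commutes with the intersection $\Omega'$ of the corresponding conjugates of $\Omega$. By (2), applied to each conjugate, $P_n\Subset\Omega'$. Taking commutants and using (2) again gives $L(\Sigma')\Subset N_n$. By (F7) and (F3), $L(\hat\Sigma)\Subset N$. In the same way, $L(\hat\Omega)\Subset N$.

Thus $X=L(\hat\Sigma\hat\Omega)$ satisfies $X\prec B$ and, by (4), $B\prec X$. In particular, $X'\cap M$ has a minimal projection. As $H$ acts ergodically on its center, $X'\cap M$ is finite dimensional. As $H$ is ICC, it equals $\mathbb C$.

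We next conjugate $X$ into $B$ by a standard argument. Choose a unital homomorphism $\theta:X\to pM_d(B)p$ and a row partial isometry $v=vp\neq0$ with $xv=v\theta(x)$. Then $vv^*=1$, and $v^*v$ is minimal in $\mathcal D=\theta(X)'\cap pM_d(M)p$. So $\theta(X)'\cap pM_d(B)p$ has a minimal projection that is not orthogonal to $v^*v$. Cutting by it and rescaling $v$, we may assume that this last algebra is $\mathbb Cp$.

The $\Lambda$-homogeneous components of elements of $\mathcal D$ lie in $\mathcal D$. Hence $\mathcal D$ is a twisted group algebra of a subgroup of $\Lambda$. It is not diffuse and $\Lambda$ is torsion-free, so $\mathcal D=\mathbb Cp$. Thus $v^*v=p$, and $X$ can be unitarily conjugated into the factor $B$.

Change the identification so that $X\subset B$. Steps 1 and 2 still apply. Each $v_h$ normalizes $X$, so each homogeneous component $y$ of $v_h$ satisfies $v_h^*y\in X'\cap M=\mathbb C$. Therefore $v_h$ is homogeneous, which proves assertion 1.

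**Step 4: proof of assertions 2 and 3.** By (4), $\pi(\Sigma)$ and $\pi(\Omega)$ are finite, hence trivial. So (4) holds inside $B=L(H_0)$. By (F6) and (F1), $H_0=K_n'\times C_n$, and there are an isomorphism $\delta_n:K_n\to K_n'$ and a unitary $x_n\in B$ with
$$x_nu_kx_n^*\in\mathbb Tv_{\delta_n(k)}\quad(k\in K_n),\qquad x_nP_n^cx_n^*=L(C_n).$$

For $h\in H$, assertion 1 shows that $L(hK_n'h^{-1})$ is unitarily conjugate in $B$ to $L(K_n')$. So $hK_n'h^{-1}$ has finite normal image in the ICC group $C_n$, and this image is trivial. Hence $K_n'\lhd H$. The same argument gives $K_j'\subset C_n$ for $j\ne n$.

We choose $w_m$ inductively so that $\operatorname{Ad}w_m=\operatorname{Ad}x_n$ on $P_n$ for all $n\le m$. Given $w_m$, the maps $\operatorname{Ad}w_m$ and $\operatorname{Ad}x_{m+1}$ embed $P_{m+1}$ as tensor factors of $D=L(K'_{\le m})'\cap B$. These embeddings are conjugate in $B=L(K'_{\le m})\bar\otimes D$. Slicing gives a nonzero intertwiner in $D$. Since both relative commutants are factors, the embeddings are unitarily conjugate in $D$. This yields $w_{m+1}$.

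For $h\in H$, the unitary $b=w_m^*v_hw_mu_{\pi(h)}^*\in B$ normalizes $\mathbb TK_{\le m}$, and induces an automorphism $\alpha$ of $K_{\le m}$. Write $b=\sum_{k\in K_{\le m}}b_ku_k$ with $b_k\in P_{>m}$. The function $k\mapsto\|b_k\|_2$ is invariant under $k\mapsto\alpha(g)kg^{-1}$. Since $K_{\le m}$ is ICC, it is supported at a single point $k$.

Put $\varphi_m(h)=k\pi(h)$. This defines a homomorphism. For $n\le m$, the image $h_n$ of $\varphi_m(h)$ is the unique element of $Y_n$ that acts on $K_n$ as $h$ acts on $K_n'$. So $h_n$ does not depend on $m$. This proves assertions 2 and 3.

**Step 5: proof of assertion 4.** Let $e_m$ be the Jones projection of $P_{\le m}\subset B$. For $h\in H_0$,
$$\|v_he_mv_h^*-e_m\|_{2,\mathrm{Tr}}^2=2-2\|E_{P_{\le m}}(v_h)\|_2^2\to0.$$
So the normal states $\mathrm{Tr}(e_m\,\cdot\,)$ are asymptotically $H_0$-invariant. Conjugation by the right action of $w_m$ identifies $\langle B,e_m\rangle$ with $\langle B,e_{L(K'_{\le m})}\rangle$ and fixes $B$. The latter algebra contains $\ell^\infty(H_0/N')$ equivariantly. Hence $H_0/N'$ is amenable. ∎

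### Proof of Theorem B

Necessity is Proposition 2 with $\Lambda=1$, which applies by (F2). The last sentence follows from Proposition 1, since every group in $\mathcal W$ has an element of infinite order.

Conversely, let $H$ be as in the statement, and put $Q=H/N$. Conjugation gives a homomorphism $H\to\prod K_n$. Let $\bar H$ be its image and let $\bar Q=\bar H/N$. Then $H$ is the fibre product $\bar H\times_{\bar Q}Q$.

The factor $L(\bar H)$ is a cocycle crossed product of the McDuff factor $L(N)$ by the amenable group $\bar Q$. The cocycle action is approximately inner, as one sees by truncating sequences $(k_n)$. It is also centrally free. Indeed, if $k_n\ne1$ for infinitely many $n$, then elements $g_n\in K_n$ not commuting with $k_n$ give a central sequence that is moved.

We apply Ocneanu's 2-cohomology vanishing theorem and uniqueness theorem [Oc]. They say that a centrally free, approximately inner cocycle action of an amenable group on a McDuff factor can be perturbed to an action, and that this action is cocycle conjugate to $\mathrm{id}\otimes\beta$, where $\beta$ is an outer action on $R$. We obtain an isomorphism
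$$L(\bar H)\cong L(N)\bar\otimes(R\rtimes\bar Q)$$
that preserves the $\bar Q$-gradings.

Tensor this isomorphism with the identity of $L(Q)$. Then restrict it to the algebra generated by the elements $x\otimes u_q$, where $x$ is homogeneous and its degree is the image of $q$. This gives $L(H)\cong L(N)\bar\otimes(R\rtimes Q)$. Since $H$ is ICC, $R\rtimes Q$ is an amenable II₁ factor. Hence $L(H)\cong L(N)\bar\otimes R\cong L(N)$. ∎

## 5. The groups in Theorem A

### 5.1. The acting group

The group $\mathrm{EL}_3(\mathbb Z[x,y])$ has property (T) [EJ]. By [Cor] it is a quotient of a torsion-free hyperbolic group $\Gamma$ with property (T). Let $a\in\Gamma$ lift the companion matrix of $X^3-xX^2+yX-1$.

Let $p\equiv2\pmod3$ be prime, and put $r=p^2+p+1$. An element $\zeta\in\mathbb F_{p^3}^\times$ of order $r$ has norm one. It generates $\mathbb F_{p^3}^\times/\mathbb F_p^\times$, because $\gcd(r,p-1)=1$. Specialize the polynomial above to the minimal polynomial of $\zeta$. This maps $\Gamma$ onto the simple group $\mathrm{SL}_3(\mathbb F_p)$. The image of $a$ has order $r$ and acts on the $r$ points of the projective plane as a single cycle.

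Choose such primes $p_{1,n}<p_{2,n}$ so that the numbers $r_{j,n}=p_{j,n}^2+p_{j,n}+1$ satisfy
$$1<r_{2,n}/r_{1,n}<1+1/n,\qquad\text{the integers }r_{1,n}r_{2,n}\ (n\ge1)\text{ are pairwise coprime}.\tag{5}$$
To do this, take large consecutive primes in the progression $-1$ modulo $3\prod_{m<n}r_{1,m}r_{2,m}$, and use the prime number theorem for progressions.

Let $\Gamma_0,\Gamma_1,\Gamma_2$ be copies of $\Gamma$, and let $a_j\in\Gamma_j$ be the copy of $a$. Define
$$\Lambda=(\Gamma_1*\Gamma_2)*_{\langle t\rangle}\Gamma_0,\qquad t=a_2^{-1}a_1,$$
where $t$ is identified with a nontrivial element of $\Gamma_0$ that is not a proper power.

An amalgam of hyperbolic groups over a virtually cyclic subgroup is hyperbolic if that subgroup is almost malnormal in one factor [KM]. Thus $\Lambda$ is torsion-free non-elementary hyperbolic.

For $j=1,2$, put $S_{j,n}=\mathrm{SL}_3(\mathbb F_{p_{j,n}})$, and put $S_{0,n}=1$. Each $\Gamma_j$ has dense image in $\mathbb S_j=\prod_nS_{j,n}$, because the simple groups involved are pairwise non-isomorphic.

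### 5.2. The summands

Fix $n$ and drop it from the notation. Put
$$O_0=\{1,\dots,r_1-1\}\ \subset\ O_1=\{1,\dots,r_1\}\ \subset\ O_2=\{1,\dots,r_2\}.$$
For $j=1,2$, let $\Gamma_j$ act on $O_j$ as on the projective plane, labelled so that $a_j$ is $o\mapsto o+1\bmod r_j$. Let $\Gamma_0$ act trivially on $O_0$.

Let $U$ be the Heisenberg group of order $\ell^3$. For every sufficiently large prime $\ell$, it has the following two properties.

**(U1)** Neither $\Gamma$ nor a point stabilizer of $\Gamma_j\curvearrowright O_j$ has a nontrivial homomorphism to $U$. Indeed, these groups have finite abelianizations, and $U$ is an $\ell$-group.

**(U2)** The algebra $\mathbb C[U]$ contains a copy of $M_2(\mathbb C)$ whose unit $e$ has trace $\delta\in[\frac1{4r_2},\frac1{2r_2}]$. Indeed, it contains $M_\ell(\mathbb C)^{\oplus(\ell-1)}$, whose minimal projections have trace $\ell^{-2}$.

Put $Z_j=U^{O_j}$, so that $Z_0\le Z_1\le Z_2$. Since $a_1$ and $a_2$ agree on $O_0$, we can form
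$$V=\big((Z_1\rtimes\Gamma_1)*_{Z_1}(Z_2\rtimes\Gamma_2)\big)*_{Z_0\times\langle t\rangle}(Z_0\times\Gamma_0).$$
This group is hyperbolic by [KM]. It contains $\Lambda$, and killing $Z_2$ retracts it onto $\Lambda$.

In the Bass–Serre trees of these amalgams, a finite-index subgroup of $\Gamma_j$ fixes no edge. So its centralizer lies in $Z_j\rtimes\Gamma_j$, and $\mathrm{vC}_V(\Gamma_j)=Z_j$.

A finite normal subgroup of $V$ therefore lies in $Z_0$ and is $\Gamma_1$-invariant. It is trivial, because $\Gamma_1$ is transitive on $O_1\ne O_0$.

**Lemma 3.** *The group $V$ embeds in a group $Y=K\rtimes\Lambda$, compatibly with the retractions onto $\Lambda$, such that $K\in\mathcal W$, condition (1) holds, and $\mathrm{vC}_Y(\Gamma_j)=Z_j$ for $j=0,1,2$.*

*Proof.* Let $\Gamma_3$ be another copy of $\Gamma$. The group $V*\Gamma_3$ is hyperbolic relative to $V$. Its subgroup $\Gamma_3$ is *suitable*: it is non-elementary, contains loxodromic elements, and normalizes no nontrivial finite subgroup.

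We use Osin's small cancellation theorem in the form [BeO, Theorem 2.1]. Given finitely many elements $t_i$, it provides $w_i\in\Gamma_3$ such that
$$\hat V=(V*\Gamma_3)/\langle\!\langle t_iw_i\rangle\!\rangle$$
contains $V$ and is hyperbolic relative to $V$, and such that the image $\hat K$ of $\Gamma_3$ is suitable.

Take as the $t_i$ the elements of $Z_2$, together with the conjugates of the generators of $\Gamma_3$ by a finite symmetric generating set of $V$. Then $\hat K$ is normal, has property (T), and contains $Z_2$. All the relators lie in the kernel of the retraction onto $\Lambda$. Hence $\hat V=\hat K\rtimes\Lambda$.

Take a loxodromic $g\in\hat K$, and add its maximal elementary subgroup to the peripheral structure. Let $T=\langle\!\langle g^k\rangle\!\rangle\le\hat K$, with $k$ sufficiently large and divisible. By the Dehn filling theorem [Os], $V$ embeds in $\bar Y=\hat V/T$, and $\bar Y$ is hyperbolic relative to $V$ and a finite group. So $\bar Y$ is hyperbolic and $V$ is almost malnormal in it. By [CIOS, Theorem 2.6],
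$$Y:=\hat V/[T,T]\in\mathcal{WR}(\mathbb Z,\bar Y\curvearrowright I),$$
with finite stabilizers. Thus $Y$ is biexact by (F2). Put $K=\hat K/[T,T]$ and $\bar K=\hat K/T$.

By almost malnormality, a finite normal subgroup of $\bar Y$ lies in $V$, so it is trivial. Hence the normal subgroup $\bar K\neq1$ is non-elementary. Its virtual centralizer in $\bar Y$ is then finite and normal, so it too is trivial. In particular, $K\in\mathcal W$.

An infinite subgroup of $\bar Y$ fixes no nonzero element of the base $\mathbb Z^{(I)}$. This gives $\mathrm{vC}_Y(K)=1$. Together with almost malnormality, it also shows that the centralizer in $Y$ of an infinite subgroup of $V$ lies in $V$. So $\mathrm{vC}_Y(\Gamma_j)=Z_j$. ∎

Restoring the index $n$, we obtain groups $K_n\supset Z_{j,n}$. We define
$$G=\Big(\bigoplus_nK_n\Big)\rtimes\Lambda.$$

**Lemma 4.** *The factor $L(G)$ is McDuff.*

*Proof.* Using (U2), define non-unital $*$-homomorphisms $\iota_{j,n}:M_2(\mathbb C)\to\mathbb C[Z_{j,n}]$ by
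$$\iota_{j,n}(x)=\sum_{o\in O_j}x^{(o)}\prod_{o'\in O_j\setminus\{o\}}(1-e^{(o')}).$$
Here superscripts denote tensor positions. The image of $\iota_{j,n}$ commutes with $\Gamma_j$, and with $K_m$ for $m\ne n$.

The three maps agree after multiplication by the projection $\prod_{o\in O_2\setminus O_0}(1-e^{(o)})$. Its trace is at least $1-(r_2-r_1+1)\delta$, which tends to $1$ by (5). So $(\iota_{2,n}(x))_n$ is a central sequence for every $x$.

Finally, $\tau(\iota_{2,n}(1))=r_2\delta(1-\delta)^{r_2-1}\ge1/8$. The central sequence algebra is therefore noncommutative, and McDuff's theorem [Mc] applies. ∎

**Lemma 5.** *Let $\psi:\Lambda\to Y_n$ be a homomorphism with $\psi(\gamma)\in Z_{j,n}\gamma$ for all $\gamma\in\Gamma_j$ and $j=0,1,2$. Then $\psi$ is conjugate to the inclusion by an element of $K_n$.*

*Proof.* By (U1), $\psi$ is the inclusion on $\Gamma_0$.

For $j=1,2$, Shapiro's lemma identifies the $Z_j$-conjugacy classes of sections of $U^{O_j}\rtimes\Gamma_j\to\Gamma_j$ with the conjugacy classes of homomorphisms from a point stabilizer to $U$. So (U1) gives $c_j\in Z_j$ with $\psi|_{\Gamma_j}=\operatorname{Ad}c_j$. Multiplying $c_j$ on the right by a constant function, we may assume $c_j(r_1)=1$.

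Since $a_1=a_2t$ and $\psi(t)=t$, we have $\psi(a_1)a_1^{-1}=\psi(a_2)a_2^{-1}$. In coordinates, this gives
$$c_2(o)c_2(o-1)^{-1}=\begin{cases}c_1(o)c_1(o-1)^{-1},&2\le o\le r_1,\\ 1,&r_1<o\le r_2.\end{cases}$$
Hence $c_1=c_2\in Z_0$. This element centralizes $\Gamma_0$, so it implements $\psi$ on all of $\Lambda$. ∎

## 6. Proof of Theorem A

Let $L(H)=M=L(G)$, with the notation of Proposition 2. We first show that $H$ has an amenable normal subgroup $Q$ with $H/Q\cong G$. We then show that $Q$ is a direct factor.

### 6.1. Lifting property (T) subgroups

Let $E_m$ be the conditional expectation onto $L(G_m)$, and put $\varepsilon_m(h)=\|v_h-E_m(v_h)\|_2^2$. These functions decrease to zero pointwise, and $1-\varepsilon_m$ is positive definite. Call $S\subset H$ *bounded* if $\varepsilon_m\to0$ uniformly on $S$.

Finite sets and property (T) subgroups are bounded. So are products and inverses of bounded sets. Moreover,
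$$\text{a bounded subset of }H_0\text{ lies in finitely many cosets of some }K'_{\le m}.\tag{6}$$
To see this, choose $m$ with $\langle E_m(v_h),v_h\rangle\ge1/2$ on the set. Then use that $E_m(v_h)\in P_{\le m}$ and that $P_{\le m}=w_m^*L(K'_{\le m})w_m\Subset K'_{\le m}$.

We have $H=K'_{\le m}\rtimes\varphi_m^{-1}(\Lambda)$. Denote the retraction onto $\varphi_m^{-1}(\Lambda)$ by $h\mapsto h^{[m]}$.

**Lemma 6.** *For each $j$ there is a property (T) subgroup $\tilde\Gamma_j\le H$ such that $\pi(\tilde\Gamma_j)$ is a finite-index subgroup of $\Gamma_j$.*

*Proof.* Write $u_\gamma=\sum_{\pi(h)=\gamma}u_\gamma(h)v_h$. The positive definite functions
$$\gamma\mapsto\|(\mathrm{id}\otimes E_m)\Delta(u_\gamma)\|_2^2=1-\sum_h|u_\gamma(h)|^2\varepsilon_m(h)$$
tend to $1$ pointwise, hence uniformly on $\Gamma_j$. Choose $m_i$ so that the last sum is at most $4^{-i}$ on $\Gamma_j$ when $m=m_i$. By averaging, every $\gamma\in\Gamma_j$ has a lift $s(\gamma)$ with $\sum_{i\ge1}2^i\varepsilon_{m_i}(s(\gamma))\le1$. So $s(\Gamma_j)$ is bounded.

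The defects $d(\gamma,\gamma')=s(\gamma\gamma')^{-1}s(\gamma)s(\gamma')$ form a bounded subset $D_0$ of $H_0$. By (6), after replacing $s$ by $s^{[m]}$ for large $m$, we may assume that $D_0$ is finite.

We now follow Fujiwara and Kapovich [FK]. Associativity gives
$$s(\gamma'')^{-1}d(\gamma,\gamma')s(\gamma'')=d(\gamma\gamma',\gamma'')^{-1}\,d(\gamma,\gamma'\gamma'')\,d(\gamma',\gamma'').$$
Put $D=\langle D_0\rangle$, and note that $s(\gamma)^{-1}\in s(\gamma^{-1})D$. The identity shows that the elements $s(\gamma)$ normalize $D$ and induce only finitely many automorphisms of it. Also, $\langle s(\Gamma_j)\rangle/D\cong\Gamma_j$. Therefore the centralizer $C$ of $D$ in $\langle s(\Gamma_j)\rangle$ is a central extension of a finite-index subgroup of $\Gamma_j$.

Consider the finitely generated subgroups of $C$ whose image in $\Gamma_j$ has finite index. Their central kernels are finitely generated, because $\Gamma_j$ is finitely presented. Choose one, $\tilde\Gamma_j$, whose kernel has minimal rank.

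A nonzero homomorphism $\tilde\Gamma_j\to\mathbb Z$ would be nonzero on this kernel, by property (T) of the image. Its own kernel would then contain a subgroup of the same kind with smaller rank. So $\tilde\Gamma_j$ has finite abelianization. By Serre's theorem on central extensions [BHV, Theorem 1.7.11], it has property (T). ∎

### 6.2. The quotient is $G$

**Lemma 7.** *After conjugating each homomorphism $h\mapsto h_n$ by an element of $K_n$, every $h\in H$ satisfies $h_n\in Z_{0,n}\pi(h)$ for all large $n$.*

*Proof.* Let $H$ act on the set $K_n$ by $h\cdot k=h_nk\pi(h)^{-1}$. Define $\rho_n:M\to M\bar\otimes L(Y_n)$ by $\rho_n(u_g)=u_g\otimes u_{gN_n}$, and put
$$X_n=(w_n\otimes1)\rho_n(w_n)^*\in M\bar\otimes L(K_n).$$
By Proposition 2(3), $X_n\rho_n(v_h)X_n^*=v_h\otimes u_{h_n}$. Also, $\rho_n(E_{n-1}(v_h))=E_{n-1}(v_h)\otimes u_{\pi(h)}$. Hence
$$\|(v_h\otimes u_{h_n})X_n(v_h\otimes u_{\pi(h)})^*-X_n\|_2\le2\,\varepsilon_{n-1}(h)^{1/2}\to0.$$
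Write $X_n=\sum_kX_{n,k}\otimes u_k$. The unit vectors $\xi_n\in\ell^2(K_n)$ given by $\xi_n(k)=\|X_{n,k}\|_2$ are then asymptotically $H$-invariant.

Let $\Omega_n\subset K_n$ be the union of the finite $\tilde\Gamma_0$-orbits. By property (T), $\xi_n$ is asymptotically supported on $\Omega_n$. It is therefore asymptotically supported on $h^{-1}\cdot\Omega_n$ for every $h$. A diagonal argument gives $c_n\in K_n$ such that, for each $h$, we have $h\cdot c_n\in\Omega_n$ for all large $n$.

Replace $h_n$ by $c_n^{-1}h_nc_n$, and $w_m$ by $w_mu_{c_1\cdots c_m}$. We may then assume $c_n=1$. For large $n$, a finite-index subgroup of $\tilde\Gamma_0$ fixes $1$, so its elements $h$ act on $K_n$ as conjugation by $\pi(h)$. By Lemma 3, $\Omega_n=Z_{0,n}$. Thus $h_n\pi(h)^{-1}=h\cdot1\in Z_{0,n}$ for all large $n$. ∎

Let $Q\lhd H$ be the kernel of $h\mapsto(h_n)_n$.

**Lemma 8.** *We have $H_0=N'\times Q$ and $H/Q\cong G$. The group $Q$ is amenable and ICC.*

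*Proof.* Let $q\in H_0$. Choose a finite set $F\subset H$ with $\pi(F\tilde\Gamma_1)=\Gamma_1$. The set $\{gqg^{-1}:g\in F\tilde\Gamma_1\}$ is bounded. By (6) and Lemma 7, for all large $n$,
$$(gqg^{-1})_n\in Z_{0,n}\quad\text{for all }g\in F\tilde\Gamma_1.$$
By Lemma 7 again, for large $n$ we have $q_n\in Z_{0,n}$, and the finitely generated group $\langle F,\tilde\Gamma_1\rangle$ maps into $Z_{1,n}\rtimes\Gamma_1$.

So every $\Gamma_1$-translate of the support of $q_n\in U^{O_1}$ lies in $O_0$. By transitivity, $q_n=1$ for large $n$. This gives $H_0=N'\times Q$. Then $Q$ is ICC because $H_0$ is, and it is amenable by Proposition 2(4).

Lift the generators of a finite presentation of $\Lambda$ to $H$. The relators become elements of $H_0$, so they vanish in $Y_n$ for large $n$. We obtain homomorphisms $\psi_n:\Lambda\to Y_n$ such that, for each $h$, we have $h_n=\psi_n(\pi(h))$ for all large $n$.

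By Lemma 7 applied to generators of the $\Gamma_j$, the map $\psi_n$ satisfies the hypothesis of Lemma 5 for large $n$. After a further conjugation, each $h$ therefore has $h_n=\pi(h)$ for all large $n$. The image of $H$ in $\prod Y_n$ is then exactly the natural copy of $G$. ∎

### 6.3. The extension is a direct product

Let $\theta:\Lambda\to\mathrm{Out}(Q)$ be the outer action given by conjugation. It is well defined because $H_0=N'\times Q$. We show that $\theta$ is trivial.

By (6), bounded subsets of $Q$ are finite. So $\tilde\Gamma_j$ acts on $Q$ with finite orbits. The closure $\bar\Gamma_j$ of its image in $\mathrm{Aut}(Q)\times\mathbb S_j$ is therefore a profinite group. Put
$$\mathcal K_j=\{\kappa\in\mathrm{Aut}(Q):(\kappa,1)\in\bar\Gamma_j\}.$$
The next lemma says that, up to a bounded error, the action on $Q$ uses only the finite quotients built into $G$.

**Lemma 9.** *The orbits of $\mathcal K_j$ on $Q$ have uniformly bounded size.*

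*Proof.* Choose $m$ with $\|E_m(v_h)\|_2\ge1/2$ for all $h\in\tilde\Gamma_j$. Put $w=w_m$ and $U_h=w^*v_{h^{[m]}}w\in P_{>m}u_{\pi(h)}$. Then $\sigma(h)\xi=U_h\xi u_{\pi(h)}^*$ defines a unitary representation of $\tilde\Gamma_j$ on $L^2(P_{>m})$.

We claim that $\sigma$ has a nonzero finite-dimensional subrepresentation. Otherwise $\sigma(h_i)\to0$ weakly along some sequence. Write $v_h=wb_hU_hw^*$, with $b_h\in P_{\le m}$ unitary. For $x,x'\in P_{\le m}$ and $y,y'\in P_{>m}$,
$$\|E_m(xy\,b_hU_h\,x'y')\|_2\le\|x\|\,\|x'\|\,|\tau(y\,\sigma(h)y')|.$$
Approximating $w$ by finite sums of elementary tensors gives $\|E_m(v_{h_i})\|_2\to0$. This contradicts the choice of $m$.

Let $\nu$ be such a subrepresentation, with orthonormal basis $\xi_1,\dots,\xi_d$. The polar part $y\in M_{1,d}(B)$ of the row $(w\xi_1,\dots,w\xi_d)$ is a nonzero partial isometry satisfying
$$v_{h^{[m]}}\,y=y\,(u_{\pi(h)}\otimes\nu(h)).$$
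For $q\in Q$, put $\Phi(q)=y^*v_qy\in M_d(B)$. Since $h$ and $h^{[m]}$ act in the same way on $Q$,
$$\Phi(hqh^{-1})=\operatorname{Ad}(u_{\pi(h)}\otimes\nu(h))\,\Phi(q).\tag{7}$$

The orbit of $q$ is finite. By (7), the entries of $\Phi(q)$ lie in a finite-dimensional subspace of $\ell^2(N)$ that is invariant under conjugation by $\pi(\tilde\Gamma_j)$. So they are supported on $\mathrm{vC}_N(\Gamma_j)=\bigoplus_nZ_{j,n}$. On this group, the action of $\Gamma_j$ extends continuously to $\mathbb S_j$.

Given $\kappa\in\mathcal K_j$, take $h_i\to(\kappa,1)$ with $\nu(h_i)$ convergent. By (7), $\Phi(\kappa q)$ is conjugate to $\Phi(q)$ by a scalar unitary matrix. So the vectors $\Phi(q')$, for $q'\in\mathcal K_jq$, have equal norms and span a space of dimension at most $d^4$.

The map $\delta_q\mapsto\Phi(q)$ is a contraction from $\ell^2(Q)$ to $L^2(M_d(B),\mathrm{Tr}\otimes\tau)$. Its Hilbert–Schmidt norm on $\ell^2(\mathcal K_jq)$ gives
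$$|\mathcal K_jq|\cdot\tau(pv_qpv_q^*)\le d^4,\qquad p=yy^*\ne0.$$
Hence orbit sizes are bounded on $Q_*=\{q:\tau(pv_qpv_q^*)\ge\tau(p)^2/2\}$.

Finally, suppose $F\subset Q$ is finite and $f^{-1}f'\notin Q_*$ for all distinct $f,f'\in F$. The inequality $\|\sum_{f\in F}v_fpv_f^*\|_2\ge|F|\tau(p)$ gives $|F|\le2/\tau(p)$. A maximal such $F$ satisfies $Q=FQ_*$. Since $|\mathcal K_j(fq)|\le|\mathcal K_jf|\,|\mathcal K_jq|$, the lemma follows. ∎

**Lemma 10.** *If the orbits of $\tilde\Gamma_j$ on $Q$ have uniformly bounded size, then $\theta(\Gamma_j)=1$.*

*Proof.* A finitely generated group has only finitely many subgroups of each finite index. So $\tilde\Gamma_j$ acts on $Q$ through a finite group, and $\theta(\Gamma_j)$ is finite. Suppose it is nontrivial. Then $Q\neq 1$, so $L(Q)\cong R$.

Outer automorphisms of the ICC group $Q$ are outer on $L(Q)$. By [Co75], outer automorphisms of $R$ act nontrivially on $R'\cap R^\omega$. Since $B=L(N')\bar\otimes L(Q)$, this algebra lies in $B'\cap B^\omega$, where $\operatorname{Ad}v_h=\operatorname{Ad}u_{\pi(h)}$. So conjugation by $\Gamma_j$ on $B'\cap B^\omega$ contains a nontrivial finite-dimensional irreducible representation $\nu$.

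For every $m$, property (T) of $K_{\le m}$ gives $B'\cap B^\omega\subset P_{>m}^\omega$. Thus $\bar\nu\otimes\ell^2(K_{>m})$ has almost invariant vectors. By property (T) of $\Gamma_j$, the representation $\nu$ is contained in $\ell^2(K_{>m})$, and hence in $\ell^2(\bigoplus_{n>m}Z_{j,n})$.

So $\nu$ extends continuously to $\mathbb S_j$, and its unique extension is trivial on $S_{j,1},\dots,S_{j,m}$ for every $m$. Then $\nu$ is trivial, a contradiction. ∎

Since $\mathbb S_0=1$, Lemmas 9 and 10 give $\theta(\Gamma_0)=1$. In particular $\theta(t)=1$, that is,
$$\theta(a_1)=\theta(a_2).$$

**Lemma 11.** *We have $\theta(\Gamma_1)=\theta(\Gamma_2)=1$.*

*Proof.* Choose $f\ge1$ such that $a_j^f$ lifts to $\tilde\Gamma_j$ for $j=1,2$. Let $(\beta_j,a_j^f)\in\bar\Gamma_j$ be the images of such lifts. Then $\beta_1\beta_2^{-1}=\operatorname{Ad}z$ for some $z\in Q$.

Some power of $\beta_1$ fixes $z$, and so commutes with $\beta_2$. After passing to powers and changing $z$, we may assume that $\beta_1$ and $\beta_2$ commute.

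Let $\{j,k\}=\{1,2\}$, and let $b$ bound the sizes of the $\mathcal K_k$-orbits. By (5) and the Chinese remainder theorem, there is a profinite integer $s_0\in\hat{\mathbb Z}$ with
$$s_0\equiv r_{k,n}\pmod{r_{1,n}r_{2,n}}\quad\text{for all }n.$$
Put $s=b!\,s_0$. We have $a_k^{fs_0}=1$ in $\mathbb S_k$. Hence $\beta_k^{s_0}\in\mathcal K_k$, and so $\beta_k^s=1$.

For integers $s_i\to s$, it follows that
$$\beta_j^s=\lim_i(\beta_j\beta_k^{-1})^{s_i}=\lim_i\operatorname{Ad}(z^{\pm s_i}).$$
Thus $\beta_j^s$ commutes with the action of the open subgroup $\mathcal U\le\bar\Gamma_j$ that fixes $z$.

Now consider $g=a_j^{fs}\in\mathbb S_j$. By (5), $r_{j,n}$ does not divide $r_{k,n}$, and it is coprime to $f\cdot b!$ for large $n$. So the $n$-th coordinate of $g$ is nontrivial for all large $n$.

The image of $\mathcal U$ in $\mathbb S_j$ is open, so it contains $S_{j,n}$ for all large $n$. Taking commutators of $(\beta_j^s,g)$ with elements of $\mathcal U$ gives
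$$(1,[g,x])\in\bar\Gamma_j\quad\text{for all }x\in S_{j,n}\text{ and all large }n.$$
These commutators generate the simple group $S_{j,n}$. Hence $\bar\Gamma_j$ contains $\{1\}\times\prod_{n\ge n_0}S_{j,n}$ for some $n_0$.

It follows that $\mathcal K_j$ has finite index in the image of $\bar\Gamma_j$ in $\mathrm{Aut}(Q)$. Lemmas 9 and 10 now give $\theta(\Gamma_j)=1$. ∎

### 6.4. Conclusion

The groups $\Gamma_j$ generate $\Lambda$, so $H$ acts on $Q$ by inner automorphisms. Since $Q$ has trivial center,
$$H=C_H(Q)\times Q\cong(H/Q)\times Q\cong G\times Q,$$
where $Q$ is amenable and ICC. Conversely, Lemma 4 and [Co76] give $L(G\times A)\cong L(G)$ for every amenable ICC group $A$.

It remains to produce continuum many examples. The whole proof applies to $G_J=(\bigoplus_{n\in J}K_n)\rtimes\Lambda$ for every infinite $J\subset\mathbb N$.

Finite subgroups of $K_n$ embed in the hyperbolic group $\bar Y_n$, so their orders are bounded. If we choose the primes $\ell$ successively large enough, the groups $K_n$ are therefore pairwise non-isomorphic. Each $K_n$ is directly indecomposable, because it is ICC, biexact and has property (T).

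A normal property (T) subgroup of $\Lambda$ fixes the Bass–Serre tree pointwise, so it lies in $\langle t\rangle$ and is trivial. Hence $\bigoplus_{n\in J}K_n$ is the subgroup of $G_J$ generated by its normal property (T) subgroups. A centerless group has at most one decomposition as a direct sum of nontrivial indecomposable subgroups. So the isomorphism class of $G_J$ determines $J$. This proves Theorem A. ∎

## References

- [AMCOS] J. F. Ariza Mejía, I. Chifan, D. Osin, B. Sun, *McDuff superrigidity for group II₁ factors*, arXiv:2511.23123.
- [BeO] I. Belegradek, D. Osin, *Rips construction and Kazhdan property (T)*, Groups Geom. Dyn. 2 (2008).
- [BHV] B. Bekka, P. de la Harpe, A. Valette, *Kazhdan's Property (T)*, Cambridge University Press, 2008.
- [BO] N. Brown, N. Ozawa, *C\*-Algebras and Finite-Dimensional Approximations*, AMS, 2008.
- [CIOS] I. Chifan, A. Ioana, D. Osin, B. Sun, *Wreath-like products of groups and their von Neumann algebras I: W\*-superrigidity*, Ann. of Math. 198 (2023).
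- [Co75] A. Connes, *Outer conjugacy classes of automorphisms of factors*, Ann. Sci. École Norm. Sup. 8 (1975).
- [Co76] A. Connes, *Classification of injective factors*, Ann. of Math. 104 (1976).
- [Cor] Y. de Cornulier, *A note on quotients of word hyperbolic groups with property (T)*, preprint, 2005.
- [CU] I. Chifan, B. Udrea, *Some rigidity results for II₁ factors arising from wreath products of property (T) groups*, J. Funct. Anal. 278 (2020).
- [CY] I. Chifan, Z. Yang, *Bi-exact wreath-like product groups*, arXiv:2609.24923.
- [DD] C. Ding, D. Drimbe, *Relative solidity for biexact groups in measure equivalence*, preprint, 2025.
- [DHI] D. Drimbe, D. Hoff, A. Ioana, *Prime II₁ factors arising from irreducible lattices in products of rank one simple Lie groups*, J. Reine Angew. Math. 757 (2019).
- [EJ] M. Ershov, A. Jaikin-Zapirain, *Property (T) for noncommutative universal lattices*, Invent. Math. 179 (2010).
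- [FK] K. Fujiwara, M. Kapovich, *On quasihomomorphisms with noncommutative targets*, Geom. Funct. Anal. 26 (2016).
- [IPV] A. Ioana, S. Popa, S. Vaes, *A class of superrigid group von Neumann algebras*, Ann. of Math. 178 (2013).
- [KM] O. Kharlampovich, A. Myasnikov, *Hyperbolic groups and free constructions*, Trans. Amer. Math. Soc. 350 (1998).
- [Mc] D. McDuff, *Central sequences and the hyperfinite factor*, Proc. London Math. Soc. 21 (1970).
- [Oc] A. Ocneanu, *Actions of Discrete Amenable Groups on von Neumann Algebras*, Lecture Notes in Math. 1138, 1985.
- [Os] D. Osin, *Peripheral fillings of relatively hyperbolic groups*, Invent. Math. 167 (2007).
- [Po] S. Popa, *Strong rigidity of II₁ factors arising from malleable actions of w-rigid groups I*, Invent. Math. 165 (2006).
- [PV] S. Popa, S. Vaes, *Unique Cartan decomposition for II₁ factors arising from arbitrary actions of hyperbolic groups*, J. Reine Angew. Math. 694 (2014).
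- [Va08] S. Vaes, *Explicit computations of all finite index bimodules for a family of II₁ factors*, Ann. Sci. École Norm. Sup. 41 (2008).
- [Va13] S. Vaes, *One-cohomology and the uniqueness of the group measure space decomposition of a II₁ factor*, Math. Ann. 355 (2013).
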